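\documentclass[12pt]{amsart}
\usepackage{fullpage,parskip,amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathbf n}
\newcommand{\rr}{\mathbf r}
\newcommand{\e}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\re}{\operatorname{Re}}

\title[Uniqueness of branched conical singularities]{Uniqueness of branched and multi-sheeted conical singularities for mean curvature flows of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
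\maketitle

\begin{abstract}
We prove that compact and asymptotically conical tangent flows of surfaces are unique in every codimension, with no assumption on their regularity or multiplicity in a compact set. The proof rests on a \L ojasiewicz-Simon inequality that remains valid at branch points, on multiple sheets, and in the presence of bubbling.
\end{abstract}

\section{\bf Introduction}

Let $(M_t)_{t\in[-1,0)}$ be a mean curvature flow (MCF) of closed immersed surfaces in $\R^N$, so that $\bd_t\mathbf x=\mathbf H$. By Huisken's monotonicity formula \cite{H}, the rescalings $\lambda M_{\lambda^{-2}t}$ subconverge as $\lambda\to\infty$ to self-similar flows. These are the \textit{tangent flows} at $(\mathbf 0,0)$, and we consider them for $t<0$. A basic problem is to decide whether they depend on the subsequence.

The tangent flow is known to be unique when it is generated by a smooth multiplicity one self-shrinker that is compact (Schulze \cite{Sch}), a round cylinder (Colding-Minicozzi \cite{CM15,CM19}), or asymptotically conical (Chodosh-Schulze \cite{CS}, Lee-Zhao \cite{LZ}). Fang-Han \cite{FH} treat certain multiplicity one minimal cones. For embedded surfaces in $\R^3$, tangent flows are always smooth and of multiplicity one \cite{I,BK}, and their uniqueness at the first singular time was recently obtained in \cite{O1}.

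Immersed surfaces and surfaces of higher codimension behave differently. Their tangent flows are in general only branched immersions \cite{I}. Multiplicities can be arbitrarily large, and curvature can be lost in trees of minimal surfaces at smaller scales \cite{BN}. The uniqueness theorems we know of that allow such bubbling use additional structure. The main examples are due to Lotay-Schulze-Sz\'ekelyhidi \cite{LSS} and Li-Sz\'ekelyhidi \cite{LS}, and concern transverse planes in zero Maslov Lagrangian flows. We show that for surfaces, no degeneration in a compact part of the self-shrinker can destroy uniqueness.

\begin{Thm}[Uniqueness of branched conical tangent flows]\label{main}
Let $(M_t)_{t\in[-1,0)}$ be a smooth MCF of closed immersed surfaces in $\R^N$. The tangent flow at $(\mathbf 0,0)$ is unique in each of the following cases.

\noindent(a) One tangent flow is generated by a varifold $\Sigma$ which, outside some ball, is either empty or a smooth multiplicity one surface smoothly asymptotic to a cone with embedded link.

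\noindent(b) For some $C$ and all $t$ close to $0$,
$$|A|\le\frac{C}{|x|}\quad\text{on}\quad M_t\cap\Big\{C\sqrt{-t}\le|x|\le3\sqrt{-t\,\log|\log(-t)|}\Big\}.$$
\end{Thm}

Thus every compact tangent flow of a surface is unique. So is every union of planes that meet pairwise only at the origin, with no Lagrangian assumption. The singularity may be of Type II, and no integrability is required. In case (b) the ends may also be immersed and have any multiplicity. The theorem does not settle uniqueness for all surfaces: it leaves out cylindrical ends, and multiple ends along which curvature concentrates. The method also gives a finiteness result.

\begin{Cor}\label{finite}
Fix $N$ and $C$. Smooth properly immersed oriented self-shrinking surfaces in $\R^N$ with genus and entropy at most $C$, and with $|A|\le C/|x|$ outside $B_C$, have only finitely many entropies.
\end{Cor}

Following Simon \cite{S}, one usually proves uniqueness by reducing the Gaussian area to a real analytic function of finitely many variables and applying the \L ojasiewicz inequality. This requires the flow to be a graph over the limit, which fails when bubbles form. For harmonic maps, inequalities near simple bubble trees have been obtained by isolating a leading interaction term \cite{MRS,Ru}. Here the bubble tree is arbitrary, and any number of terms may vanish.

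We parametrize the compact part of a time slice conformally. The bubbles carry no area in the limit, so all that degenerates is the conformal structure, through necks of lengths $L_1,\dots,L_k\to\infty$. We reduce the Gaussian area to a function $f(a,L)$, where $a$ is finite-dimensional. This function need not be analytic in the $e^{-L_i}$. It has asymptotic expansions, possibly divergent, whose coefficients are polynomials in the $L_i$, as does the Dulac map of a resonant saddle.

The main difficulty is to prove a gradient inequality for such functions. The lengths may be of unrelated sizes, and may be tied to $a$ and to one another by relations such as $L_2=e^{L_1}$. Moreover, one must exclude oscillating terms that no expansion detects. We use Ilyashenko's Phragm\'en-Lindel\"of argument \cite{Il} on a tower of scales, together with the classical induction for local uniformization (cf.\ \cite{BM}). Nested expansions of this kind come from the study of transseries and limit cycles \cite{DMM,KRS,O2}; we prove everything we need about them. The resulting inequality has a logarithmic modulus in place of a power. As in Kurdyka's work \cite{K}, this suffices for finite length. The passage from the inequality to uniqueness follows the plan of \cite{CS,LZ}.

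Section \ref{sec:prelim} treats the ends and the conformal structure of almost self-shrinking surfaces. Section \ref{sec:neck} contains the estimates on necks and the finite-dimensional reduction. The \L ojasiewicz-Simon inequalities are proved in Section \ref{sec:LS}, and Theorem \ref{main} in Section \ref{sec:unique}.

\section{\bf Geometric and analytic preliminaries}\label{sec:prelim}

We write $\rho=e^{-|x|^2/4}$, $F(M)=\int_M\rho$ and $\varphi=\mathbf H+x^\perp/2$. Areas are counted with multiplicity. We pass to subsequences without changing notation, and the constants $c,C>0$ do not depend on the index of the sequence.

\begin{Def}\label{almost}
Let $M_j\subseteq\R^N$ be smooth properly immersed oriented surfaces without boundary, and let $0<\e_j\to0$. The sequence is \textit{almost self-shrinking} if there are constants $C_0,C_1,\dots$ such that the following hold.

\noindent(1) The total genus of $M_j$ is at most $C_0$, and $\operatorname{Area}(M_j\cap B_r(y))\le C_0r^2$ for all $y,r$.

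\noindent(2) $\int_{M_j}|\varphi|^2\rho\le\e_j^2$.

\noindent(3) For every $k\ge0$, on $\{C_0^2\le|x|^2\le7\log(1/\e_j)\}$ we have
$$|\nabla^kA|\le C_k|x|^{-1-k},\qquad|\nabla^k\varphi|\le C_k\e_je^{|x|^2/7}.$$
\end{Def}

We fix such a sequence in this section and the next.

\subsection{Estimates on ends}
For $C_0^2\le|x|^2\le\frac{13}2\log(1/\e_j)$, condition (3) gives $|x^\perp|+|x||\nabla^\perp x^\perp|\le C/|x|$. Along the gradient lines of $|x|$, the direction $x/|x|$ and the tangent plane therefore turn at the rate $O(|x|^{-3})$. So for a large fixed $R$, the part of this region outside $B_R$ consists of annuli, each close to the cone over its boundary curve. By (1) and (3) their number is bounded, and the lengths of their links are bounded above and below independently of $R$.

Let $\Gamma$ be a finite union of circles with coordinate $\theta$, and set $|\bd|=(-\bd_\theta^2)^{1/2}$. For an end with parametrized boundary $R\zeta\colon\Gamma\to\R^N$, let $\nu$ be the unit conormal pointing into the end, and put $\n=R|\zeta'|\nu$.

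\begin{Pro}\label{ends}
Let $R$ be large. Suppose that $R\zeta_j$ parametrizes $M_j\cap\bd B_R$ and that $\zeta_j$ converges smoothly to an immersion $\zeta_\infty$. After passing to a subsequence, each $\zeta$ near $\zeta_\infty$ in $C^{2,1/2}(\Gamma,\R^N)$ determines self-shrinking ends $\mathcal E(\zeta)$ with boundary $R\zeta$, with the following properties.

\noindent(1) The maps $G(\zeta):=F(\mathcal E(\zeta))$ and $\n(\zeta)\in C^{1,1/2}$ are analytic, and $\delta G=-\int_\Gamma\langle\n,R\,\delta\zeta\rangle\rho\,d\theta$.

\noindent(2) At $\zeta_\infty$, we have $(\delta\n)^\perp=-|\bd|(R\,\delta\zeta)^\perp$ modulo a compact operator.

\noindent(3) If $\n_j$ is the corresponding vector for $M_j\setminus B_R$, then
$$\|\n(\zeta_j)-\n_j\|_{C^{1,1/2}}\le C\e_j,\qquad|G(\zeta_j)-F(M_j\setminus B_R)|\le C\e_j^{4/3}.$$
\end{Pro}

\begin{proof}
The statement is unaffected by a fixed reparametrization, so we let $\zeta_\infty$ have unit speed. Let $E\to\Gamma$ be the normal bundle of the cone over $\zeta_\infty$, which we trivialize. Put $t=r^{-2}$, $T=R^{-2}$ and $D=(r\bd_r,\bd_\theta)$. Consider the surfaces
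$$\mathbf x=r\big(\zeta(\theta)+w(t,\theta)\big),\qquad w\in E_\theta,\quad w(T,\cdot)=0.$$
Let $\Pi$ be the projection to $E$ along the tangent plane. Since $r\mathbf x_r$ is tangent and $\mathbf x-r\mathbf x_r=2w_t/r$, we have
\begin{equation}\label{endeq}
r\,\Pi\varphi=w_t+g^{ab}D_aD_bw+B.
\end{equation}
The scalars $g^{ab}$ are analytic in $(\zeta,\zeta',w,Dw)$ and equal $\delta^{ab}$ for $\zeta=\zeta_\infty$, $w=0$. The vector $B$ is analytic in these variables and $\zeta''$.

Set $r_j^2=6\log(1/\e_j)$. For $R\le r\le r_j$, the surface $M_j$ has the above form with $\zeta=\zeta_j$ and $w=w_j$, where $|w_j|+|Dw_j|\le CT$ and $|D^kw_j|\le C_k'$. A subsequence converges to a solution $w_\infty$ of $\varphi=0$ on $(0,T]$ with the same bounds.

\textit{Existence.} Use the norm $\|h\|=\sup_t\|h(t,\cdot)\|_{C^{1/2}}$ on continuous functions. Let $\mathcal K=\bd_t+4(t\bd_t)^2$. We claim that the problem $(\mathcal K+\bd_\theta^2)w=h$, $w(T)=0$, has a unique bounded solution, and that
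\begin{equation}\label{model}
T^{-1}\|w\|+T^{-1/2}\|Dw\|+\|D^2w\|+\|w_t\|\le C\|h\|.
\end{equation}
Uniqueness follows from the maximum principle with the barrier $\log(T/t)$. For existence, take $w=-\int_0^\infty e^{s\mathcal K}e^{s\bd_\theta^2}h\,ds$, using the Dirichlet semigroup of $\mathcal K$. This semigroup is positive and contracts the sup norm, and $\int_0^\infty e^{s\mathcal K}1\,ds\le T$ since $\mathcal K(T-t)\le-1$. The Littlewood-Paley pieces of frequency $2^n$ in $\theta$ thus satisfy
$$\sup|w_n|\le C\min(T,4^{-n})\sup|h_n|,\qquad\sup|\mathcal Kw_n|\le C\sup|h_n|.$$
The function $y=\bd_tw_n$ solves $4t^2y'+(1+4t)y=\mathcal Kw_n$. The homogeneous solution $t^{-1}e^{1/(4t)}$ is excluded because $w_n$ is bounded, so $\sup|y|\le\sup|\mathcal Kw_n|$. This also bounds $(t\bd_t)^2w_n$, and interpolation in $\log t$ bounds $t\bd_tw_n$. We obtain \eqref{model}.

With respect to these norms, the linearization of \eqref{endeq} at $(\zeta_\infty,w_\infty)$ differs from $\mathcal K+\bd_\theta^2$ by $O(T^{1/2})$. For large $R$, the implicit function theorem gives an analytic family $w(\zeta)$ with $\varphi=0$. The first variation formula gives (1). The normal part $J$ of a variation solves the Jacobi equation, whose principal part is the Laplacian. Up to terms of order zero, $(\delta\nu)^\perp=\nabla_\nu J$. This gives (2).

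\textit{Comparison.} On $R\le r\le r_j$, the difference $z=w_j-w(\zeta_j)$ satisfies
$$|Pz|\le C\big(|z|+|Dz|+\e_je^{r^2/6}\big),\qquad P=\bd_t+g^{ab}D_aD_b.$$
Where $z\ne0$ we have $P|z|^{5/4}\ge\frac54|z|^{-3/4}\big(\langle z,Pz\rangle+\frac14|Dz|_g^2\big)$, and hence
$$P|z|^{5/4}\ge-C|z|^{5/4}-C\e_j^{5/4}e^{5r^2/24}.$$
Since $g^{ab}$ is close to $\delta^{ab}$ and $\frac5{24}<\frac14$, we have $Pe^{5r^2/24}\le-cr^4e^{5r^2/24}$. Also, $z=0$ at $r=R$, and $|z|\le1=\e_je^{r_j^2/6}$ at $r=r_j$. The maximum principle gives $|z|\le C\e_je^{r^2/6}$. Elliptic estimates then give $|Dz|\le Cr^C\e_je^{r^2/6}$ for $r\le r_j-1$, and $\|z\|_{C^{2,1/2}}\le C\e_j$ near $r=R$. This proves the first part of (3).

Finally, expand $F$ along the segment from $w(\zeta_j)$ to $w_j$ over $r\le r_j-1$. Along it $\rho\le e^{-(1-\eta)r^2/4}$, with $\eta$ small. The first variation is a boundary term at $r=r_j-1$. This term and the Gaussian areas of the two remaining tails are at most $Cr_j^Ce^{-(1-2\eta)r_j^2/4}$. The second variation is at most
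$$C\e_j^2\int_R^{r_j}r^Ce^{r^2/3-(1-\eta)r^2/4}\,dr.$$
All of these are $O(\e_j^{4/3})$, because $e^{-r_j^2/4}=\e_j^{3/2}$.
\end{proof}

\subsection{Conformal structure of the compact part}
For a map $u$ from a Riemannian surface to $\R^N$, set
$$E(u)=\frac12\int|\nabla u|^2\rho(u),\qquad\cT(u)=\Delta u-Q(u),\qquad Q(u)=\frac12\langle u,\nabla_iu\rangle\nabla_iu-\frac14|\nabla u|^2u.$$
The Euler-Lagrange equation of $E$ is $\cT(u)=0$. For a conformal immersion, $E(u)$ is the Gaussian area, $\Delta u=\frac12|\nabla u|^2\mathbf H$, and $\cT(u)=\frac12|\nabla u|^2\varphi$. On any subdomain, H\"older's inequality then gives
\begin{equation}\label{holder}
\|\Delta u\|_{L^{3/2}}\le C\|\mathbf H\|_{L^2(d\mu)}\|\nabla u\|_{L^6},\qquad\|\cT(u)\|_{L^{3/2}}\le C\|\varphi\|_{L^2(d\mu)}\|\nabla u\|_{L^6},
\end{equation}
where $d\mu$ is the induced area. Recall that $W^{2,3/2}\subseteq W^{1,6}$ in dimension two.

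On a cylinder $[0,L]\times S^1$ with coordinates $(s,\theta)$, let $Z(s)$ be the part within distance one of $\{s\}\times S^1$. We write $u=\bar u+u^\circ$, where $\bar u(s)$ is the mean over $\theta$.

\begin{Pro}\label{core}
Let $\delta_1>0$. After passing to a subsequence, $M_j\cap\overline B_R$ has a conformal parametrization $u_j$ of the following kind. The domain consists of a fixed compact surface $S$ with a metric $h_{\sigma_j}$, and of $k$ necks $[0,L_{j,i}]\times S^1$ with $L_{j,i}\to\infty$. Here $h_\sigma$ is a finite-dimensional analytic family and $\sigma_j\to0$. The end pieces $\{s\le2\}$ and $\{s\ge L-2\}$ of each neck are identified with fixed flat boundary collars of $S$. The rest $\Gamma$ of $\bd S$ has a fixed flat collar and is mapped to $\bd B_R$. Moreover:

\noindent(1) $u_j\to u_\infty$ in $W^{2,3/2}(S)$, and smoothly near $\Gamma$. The limit is smooth, satisfies $\cT(u_\infty)=0$, and is an immersion near $\Gamma$.

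\noindent(2) $\cT(u_j)=O(\e_j)$ in $L^{3/2}(S)$, and in $C^1$ near $\Gamma$.

\noindent(3) On each neck, $\|\nabla u_j\|_{L^6(Z(s))}\le\delta_1\big(e^{-3s/4}+e^{-3(L-s)/4}\big)$.
\end{Pro}

\begin{proof}
We use Gromov's device of marking a net \cite{G}. Fix a small $\delta$. On subsets of $M_j\cap B_R$ of area $O(\delta^2)$ we have $\int|\mathbf H|^2=O(\delta^2+\e_j^2)$. By the Michael-Simon inequality, intrinsic balls of radius $\delta/2$ have area at least $c\delta^2$. Mark a maximal intrinsically $\delta$-separated set among the points at distance at least $\delta$ from the boundary. The number of marked points is bounded, and every point is within $3\delta$ of one. Each component contains at least three of them, since it either contains a boundary collar or has $\int|\mathbf H|^2\ge16\pi$. We may thus assume that the marked topological type is fixed.

We now apply Deligne-Mumford compactness to the doubles across the boundary; see \cite{HK}, and \cite{Liu} for the version with an involution. It says that, along a subsequence, they are obtained from one stable nodal surface by plumbing the nodes and by a finite-dimensional Beltrami deformation, with parameters tending to zero and compatibly with the involution. The Beltrami differentials can be supported away from the nodes and the fixed curves. We may assume that the twist angles of the plumbings converge. We realize their deviations from the limit by shearing the metric on annuli next to the necks, and include these deviations in $\sigma$.

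Every point of the nodal limit, node or not, has a neighborhood corresponding to regions of area $O(\delta^2)$. Indeed, the total area is bounded, so an annulus of large fixed modulus contains a concentric circle of induced length at most $\delta$. The point is therefore enclosed by one or two such circles, together with at most one marked point. The enclosed region is covered by three intrinsic balls of radius $4\delta$, and the area ratio bound applies.

No node is fixed by the involution. Otherwise its neck would meet the boundary and have diameter $O(\delta)$, so it would lie in the doubled collar, where the geometry is bounded. The neck contains essential circles of length tending to zero. These would bound discs with at most one marked point, contradicting stability. This proves the description of the domain.

On the neighborhoods just found, $\|\mathbf H\|_{L^2}$ is small. Applying \eqref{holder} with a cutoff function and absorbing, we get uniform local $W^{2,3/2}$ bounds. Then $\cT(u_j)=O(\e_j)$ in $L^{3/2}$, and $Q(u_j)$ subconverges in $L^{3/2}$. Hence $u_j$ subconverges in $W^{2,3/2}$ to a smooth solution. Near $\Gamma$ the images converge smoothly. In convergent isothermal charts, the $u_j$ are bounded injective holomorphic maps that are real on the real axis. They converge smoothly by reflection. The limit is not constant, since it covers the boundary curve, so it is an immersion by Hurwitz's theorem. This gives (1) and (2).

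On a neck, conformality gives $|\nabla u_j|^2=2|\bd_\theta u_j^\circ|^2$. Let $\chi(s)$ cut off the two ends, and put $m_l=\|\chi\nabla u_j\|_{L^6(Z(l))}$. Applying the Green's operator of the infinite cylinder to $\Delta(\chi u_j^\circ)$ and using \eqref{holder}, we get
$$m_l\le C\big(e^{-l}+e^{-(L-l)}\big)+C\delta\sum_{l'}e^{-|l-l'|}m_{l'}.$$
For small $\delta$ this implies (3) with some constant in place of $\delta_1$. Moving a long fixed piece of each end of the neck into $S$ makes the constant as small as we wish.
\end{proof}

\section{\bf Estimates on necks and a finite-dimensional reduction}\label{sec:neck}

\subsection{Dulac functions}
For $K\ge2$, let $\HH_K=\{L\in\C:\re L>K\log(2+|L|)\}$. Let $\mathcal B$ be a ball about $0$ in a complexified Banach space. An \textit{exponential polynomial} on $\mathcal B\times\HH_K^k$ is a finite sum of terms $c(a)L^\beta e^{-\lambda\cdot L}$, where $\lambda\in\frac14\mathbb Z^k$ and $c$ is a bounded holomorphic map to a Banach space.

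\begin{Def}
A \textit{Dulac function} is a uniform limit of bounded exponential polynomials on some $\mathcal B\times\HH_K^k$ that is real at real points. We regard it as a germ at the \textit{corner} $(a,L)=(0,\infty)$, so we may shrink $\mathcal B$ and increase $K$.
\end{Def}

\begin{Lem}\label{expand}
For a Dulac function $f$, each variable $L_i$, and each $J$,
$$f=\sum_{0\le l<J}P_le^{-lL_i/4}+O\big(|L_i|^{d_J}e^{-J\re L_i/4}\big),$$
uniformly in the other variables. Each $P_l$ is a polynomial in $L_i$ whose coefficients are Dulac functions of the other variables, and $P_0$ does not depend on $L_i$.
\end{Lem}

\begin{proof}
Let $f=\sum P_l(L)e^{-lL/4}$ be a scalar exponential polynomial in one variable with $|f|\le1$ on $\HH_K$. Then only $l\ge0$ occur, and $P_0$ is constant. It suffices to bound the degrees, the coefficients, and the remainders in terms of $J$ and $K$ alone, since such bounds pass to uniform limits.

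Put $r_J=\sum_{l\ge J}P_le^{-(l-J)L/4}$. Suppose that $P_0,\dots,P_{J-1}$ have bounded degrees, and coefficients at most $M$. On $\bd\HH_K$ we have $|e^L|=(2+|L|)^K$, so
\begin{equation}\label{rem}
|r_J|\le C(1+M)|L|^{d_J}
\end{equation}
there. As $r_J$ has polynomial growth in the right half-plane, the Phragm\'en-Lindel\"of principle gives \eqref{rem} throughout $\HH_K$. In particular $\deg P_J\le d_J$. Now write $P_J=r_J-e^{-L/4}r_{J+1}$, and apply \eqref{rem} for $J$ and $J+1$ on a real interval $[L_0,L_0+1]$. For a large fixed $L_0$, the contribution of $P_J$ to the right side can be absorbed. This bounds its coefficients.
\end{proof}

Dulac functions are closed under products. They are also closed under substituting, for $a$, a Dulac function that vanishes at the corner, as one sees by expanding in $a$. The contraction mapping proof of the implicit function theorem therefore works in this class whenever the linearization at the corner is invertible.

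\subsection{Exact necks}
Fix $p_0\in\overline B_R$. The \textit{data} of a map $u$ on $[0,L]\times S^1$ are $d=(\alpha,\beta,p,v)$, where
\begin{gather*}
\alpha=\tfrac12\big(u^\circ-|\bd|^{-1}u^\circ_s\big)(0),\qquad\beta=\tfrac12\big(u^\circ+|\bd|^{-1}u^\circ_s\big)(L),\\
p=\bar u(L/2)-p_0,\qquad v=e^{L/4}\bar u_s(L/2).
\end{gather*}
Every $u\in W^{2,3/2}$ satisfies $u=u_d+\cG\Delta u$, where
\begin{align*}
u_d&=p_0+p+e^{-L/4}(s-L/2)v+e^{-s|\bd|}\alpha+e^{-(L-s)|\bd|}\beta,\\
\cG h&=\int_{L/2}^s(s-s')\bar h\,ds'-\frac1{2|\bd|}\Big(\int_0^se^{-(s-s')|\bd|}h^\circ ds'+\int_s^Le^{-(s'-s)|\bd|}h^\circ ds'\Big).
\end{align*}
We use the weight $\omega(s)=e^{-\re s/4}+e^{-\re(L-s)/4}$.

\begin{Lem}\label{neck}
For large $L$ and small $d$, with $\alpha,\beta$ measured in $H^3(S^1)$, there is a solution $u[d,L]$ of $\cT(u)=0$ with data $d$ such that
$$\sup_s\big(\|u(s)-p_0\|_{H^2}+\omega(s)^{-1}\|\nabla u(s)\|_{H^1}\big)\le C\|d\|.$$
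It is uniformly Lipschitz in $d$ for this norm. Its energy, and its restrictions to the two end pieces as elements of $W^{2,3/2}$, are Dulac functions of $(d,L)$.
\end{Lem}

\begin{proof}
We solve $u=u_d+\cG Q(u)$ for complex $d$ and $L\in\HH_K$. The variable $s$ runs along the polygonal path with vertices $0$, $\frac12\re L$, $\frac12\re L+i\operatorname{Im}L$ and $L$. This path contains $L/2$, and $\re s$ is nondecreasing along it. On its vertical side, $|L|\omega\le1$ when $K$ is large.

The space $H^1(S^1)$ is an algebra, and $\|e^{-z|\bd|}\|\le e^{-\re z}$ on functions of mean zero for $\re z\ge0$. Hence $\cG$ maps functions with $\|h(s)\|_{H^1}\le\omega(s)^2$ to a bounded set for the norm in the statement. Since $Q$ is quadratic in $\nabla u$, the Picard iterates converge uniformly in $d$ and $L$.

If $\alpha$ and $\beta$ are trigonometric polynomials, then each iterate is an exponential polynomial in $s$ and $L$, because $Q$ is a polynomial. In particular the iterates do not depend on the path. Fourier truncation converges in $H^2$ uniformly on bounded subsets of $H^3$. So the restrictions to the end pieces are Dulac functions; here the equation controls $u_{ss}$. For the energy, we integrate along the same path, on which $\int\omega^2|ds|\le C$, and approximate $\rho(u)$ by Taylor polynomials.
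\end{proof}

\subsection{The reduced Gaussian area}
For a scalar Dulac function of finitely many variables, set
$$|\nabla f|:=|\bd_af|+\sum_ie^{L_i/8}|\bd_{L_i}f|.$$

\begin{Pro}\label{reduce}
After passing to a subsequence, there are such a function $f$ and real points $x_j=(a_j,L_j)$ tending to the corner with
$$|f(x_j)-F(M_j)|\le C\e_j^{4/3},\qquad|\nabla f|(x_j)\le C\e_j.$$
\end{Pro}

\begin{proof}
Apply Proposition \ref{core} with a small $\delta_1$, and then Proposition \ref{ends} with $R\zeta_j=u_j|_\Gamma$. All parameters other than $L$ are centered at their limits as $j\to\infty$.

\textit{Step 1: the surface $S$.} The Dirichlet problem for the linearization of $\cT$ at $u_\infty$ is Fredholm. Choose a finite-dimensional space $\mathcal V$ of smooth functions complementary to its range, and a projection $\pi$ onto its kernel. The inverse function theorem gives an analytic family $W(\xi,\zeta,a',\sigma)\in W^{2,3/2}(S)$ with
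$$\cT_{h_\sigma}(W)\in\mathcal V,\qquad W|_{\bd S\setminus\Gamma}=\xi,\qquad W|_\Gamma=R\zeta,\qquad\pi W=a'.$$
Here $\xi$ lies in the trace space and $\zeta\in C^{2,1/2}$. By elliptic regularity, $W$ is also analytic with values in $C^{2,1/2}$ near $\Gamma$, and in every $C^l$ on compact subsets of the interior. Let $W_j$ be the member of the family with the same parameters as $u_j$. By Proposition \ref{core}(2), $W_j-u_j=O(\e_j)$ in $W^{2,3/2}(S)$, and in $C^{2,1/2}$ near $\Gamma$.

\textit{Step 2: the necks.} On each neck take $p_0=\lim\bar u_j(L/2)$. The data $p_j,v_j$ of $u_j$ tend to zero by Proposition \ref{core}(3) and \eqref{holder}. The circles $s=0,L$ lie in the interior of $S$. So $W$ determines data $\alpha,\beta\in H^3$ that are small and depend analytically on the parameters, with compact linearization. Together with $p,v$ they determine an exact neck.

Let $\hat u_j$ be the exact neck determined by $W_j,p_j,v_j$. Use a cutoff function to replace $u_j$ by $W_j$ near $s=0,L$. The resulting map $\tilde u_j$ has the same data as $\hat u_j$, and $\|\cT(\tilde u_j)\|_{L^{3/2}(Z(s))}\le C\e_j\omega(s)$. Thus
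$$\tilde u_j-\hat u_j=\cG\big(Q(\tilde u_j)-Q(\hat u_j)+\cT(\tilde u_j)\big).$$
The operator $\cG$ is uniformly bounded from the norm $\sup_s\omega(s)^{-1}\|h\|_{L^{3/2}(Z(s))}$ to the norm
$$\|z\|_*=\sup|z|+\sup_s\omega(s)^{-1}\|\nabla z\|_{W^{1,3/2}(Z(s))}.$$
Since $\delta_1$ is small, the difference of the $Q$ terms can be absorbed. We get $\|u_j-\hat u_j\|_*\le C\e_j$.

\textit{Step 3: matching.} Consider the following equations for $(\xi,\zeta)$, with parameters $(a',\sigma,p,v,L)$:
\begin{enumerate}
\item[(i)] $\xi$ equals the trace of the exact necks on the circles $s=2$ and $s=L-2$;
\item[(ii)] $|\zeta|^2=1$;
\item[(iii)] on $\Gamma$, the part of $\bd_nW-\n(\zeta)$ orthogonal to $\nu(\zeta_\infty)$ vanishes.
\end{enumerate}
Here $\bd_n$ is the outward normal derivative. These are Dulac equations. Conformality gives $\bd_nu_j=\n_j$. So by Steps 1 and 2 and Proposition \ref{ends}(3), the parameters of $u_j$ satisfy them up to $O(\e_j)$.

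We compute their linearization in $(\xi,\zeta)$ at the corner, modulo compact operators. Equation (i) gives $\delta\xi$. Decompose $V=R\,\delta\zeta$ into its normal part $V^\perp$, its conormal part $V_\nu$, and its part $V_e$ along the boundary curve. We have $\delta(\bd_nW)=|\bd|V$, and differentiating $\langle\n,\zeta'\rangle=0$ gives $(\delta\n)_e=-\bd_\theta V_\nu$. With Proposition \ref{ends}(2), the remaining equations give
$$2|\bd|V^\perp,\qquad\tfrac2R\langle\zeta_\infty,V\rangle,\qquad|\bd|V_e+\bd_\theta V_\nu.$$
Since $\langle\zeta_\infty,\nu\rangle\ne0$ and $\langle\zeta_\infty,\zeta_\infty'\rangle=0$, this system is triangular in $(V^\perp,V_\nu,V_e)$ with Fredholm diagonal entries. So the linearization is Fredholm.

Solve the equations projected to its range, prescribing the kernel component $a''$. This gives $(\xi,\zeta)$ as a Dulac function of $x=(a,L)$, where $a=(a',a'',\sigma,p,v)$. If $x_j$ denotes the parameters of $u_j$, the solution at $x_j$ is within $O(\e_j)$ of the boundary values of $u_j$.

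\textit{Step 4: the function $f$.} Glue $W$ to the exact necks by a fixed cutoff function on the end pieces, and call the result $U(x)$. Then
$$f(x):=E(U(x))+G(\zeta(x))$$
is a Dulac function. At $x_j$, the difference $U-u_j$ is $O(\e_j)$ in $W^{2,3/2}(S)$, in $C^{2,1/2}$ near $\Gamma$, and in $\|\cdot\|_*$. On a fixed domain, the first variation of $E+G$ is
\begin{equation}\label{firstvar}
-\int\langle\cT(u),\delta u\rangle\rho+\int_\Gamma\langle\bd_nu-\n,\delta u\rangle\rho\,d\theta.
\end{equation}
At $u_j$ this is $O(\e_j\sup|\delta u|)$. Taylor's formula gives $f(x_j)=E(u_j)+G(\zeta_j)+O(\e_j^2)$, and the first estimate follows from Proposition \ref{ends}(3).

At $U(x_j)$, the tension is supported in $S$. Both it and $\bd_nU-\n$ are $O(\e_j)$. On $S$ we have $\bd_aU=O(1)$, and $\bd_{L_i}U=O(e^{-L_i/8})$ by Lemma \ref{expand} and Cauchy's estimate. This controls the contribution of \eqref{firstvar} to $|\nabla f|$.

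It remains to account for the variation of the metric, which is paired with the trace-free part of $\rho\,dU\otimes dU$. This tensor vanishes for $u_j$. For $U$ it is therefore $O(\e_j)$ in $L^1(S)$, which handles $\sigma$. We vary $L_i$ by stretching the middle piece $Z(L_i/2)$, where the tensor is $O(\e_je^{-L_i/4})$ in $L^1$. This proves the second estimate.
\end{proof}

\section{\bf \L ojasiewicz-Simon inequalities}\label{sec:LS}

For small $s>0$, put $\ell_1=\log(1/s)$, $\ell_{i+1}=\log\ell_i$, and
$$\Psi_k(s)=s\,\ell_1\cdots\ell_{k-1}\ell_k^2,\qquad\Psi_k(0)=0.$$
Near zero, $\Psi_k$ is increasing and $1/\Psi_k$ is integrable. Also $\Psi_{k+1}/\Psi_k\to0$ as $s\to0$.

To bound the gradient of a Dulac function along a given sequence, we find coordinates in which the function is a monomial times a unit. The construction has finitely many steps, so we may assume that each ratio we consider has a limit in $[-\infty,\infty]$.

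\subsection{Towers}
\begin{Def}
A \textit{tower} of height $n$ has \textit{small coordinates} $b\in\C^m$ and \textit{scales} $X_1,\dots,X_n$. We put $X_0=1$. A \textit{monomial} is a function $\m=e^{-\lambda\cdot X}$ with $\lambda\in\R^n$, and its \textit{level} is the last $i$ with $\lambda_i\ne0$. A term is \textit{negligible}, written $\mathsf o$, if it is $O(e^{-c\re X_1})$. A \textit{unit} has the form $g(b)+\mathsf o$ with $g$ analytic and $g(0)\ne0$.

The scales, domains $\Omega_i(K)$, and algebras $\cA_i$ are defined inductively. Let $\Omega_0(K)=\{|b|<1/K\}$, and let $\cA_0$ be the real convergent power series in $b$.

\noindent(1) The scale $X_i$ is either \textit{free}, that is, a new complex coordinate, or \textit{bound}, that is, a monomial times a unit in $\cA_{i-1}$.

\noindent(2) $\Omega_i(K)$ consists of the points over $\Omega_{i-1}(K)$ with $\re X_i>K\re X_{i-1}$. We keep only the components containing real points.

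\noindent(3) $\cA_i$ consists of the holomorphic functions $f$ on some $\Omega_i(K)$, real at real points, with the following property. There are real exponents $\lambda_0<\lambda_1<\dots\to\infty$ and $f_\nu\in\cA_{i-1}$ such that, for every $J$,
$$f=\sum_{\lambda_\nu\le J}f_\nu e^{-\lambda_\nu X_i}+O(e^{-J\re X_i})\quad\text{on some }\Omega_i(K_J).$$

A tower always comes with a \textit{marked sequence} of real points along which $b\to0$ and $X_i/X_{i-1}\to\infty$. Functions and estimates are understood on $\Omega_n(K)$ for large $K$.
\end{Def}

We record three consequences of the definition.

\noindent\textbf{(T1)} A monomial of level $i$ with $\lambda_i>0$ is $O(e^{-c\re X_i})$. Elements of $\cA_i$ are $O(e^{C\re X_i})$. If $X_q$ is bound and $X_p$ is an earlier bound scale or $X_0$, then $X_q/X_p\ge e^{cX_1}$ at real points. Indeed, the monomial in this ratio tends to infinity along the marked sequence.

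\noindent\textbf{(T2)} The algebra $\cA_n$ is closed under coordinate derivatives, and expansions may be differentiated termwise. By induction, the scales have derivatives $O(e^{C\re X_{n-1}})$. So for $K'\gg K$, a polydisc of radius $ce^{-C\re X_{n-1}}$ about a point of $\Omega_n(K')$ lies in $\Omega_n(K)$, and the scales vary by at most one on it. Cauchy's estimate on this polydisc gives the claim.

\noindent\textbf{(T3)} Let $\mathcal C$ be the curve on which $b=0$ and $X_i=X_1X_{i-1}$ for all free $X_i$ with $i>1$. It is parametrized by $X_1$, which is always free. For $K'\gg K$, every real point of $\Omega_n(K')$ can be joined to $\mathcal C$ through real points of $\Omega_n(K)$.

To see this, use as coordinates $b$, $X_1$, and the ratios $\kappa_i=X_i/X_{i-1}$ for the other free scales. Lower the $\kappa_i$ to $K'$ one at a time, starting with the last. While $\kappa_s$ is lowered, each bound $X_q$ with $q>s$ stays larger than $KX_{q-1}$. This follows from (T1) if there is a bound scale between $X_s$ and $X_q$, or if the monomial of $X_q$ has level at least $s$. Otherwise $X_q$ changes by a factor close to one while $X_{q-1}$ decreases. Finally, the set $\{|b|<1/K',\ K'\le X_1,\ K'\le\kappa_i\le X_1\}$ is connected and lies in $\Omega_n(K)$ by (T1).

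\begin{Lem}[Quasianalyticity]\label{QA}
Every nonzero $f\in\cA_n$ has the form $\m\,(g(b)+\mathsf o)$ with $g\not\equiv0$. If $f$ is bounded, then $f=g(b)+r_1+\dots+r_n$ for some analytic $g$, where $r_i\in\cA_i$ has only positive exponents. In that case, for each free $X_s$,
\begin{equation}\label{dY}
\bd f/\bd X_s=O(e^{-c\re X_s}).
\end{equation}
\end{Lem}

\begin{proof}
We use induction on $n$. It suffices to show that $f=0$ if all its coefficients $f_\nu$ vanish. The first two assertions then follow by taking leading coefficients repeatedly, and \eqref{dY} follows from (T2). All derivatives of such an $f$ also have vanishing coefficients. By (T3), it is thus enough to show that $f=0$ far out on $\mathcal C$.

Put $Z_0=\log X_1$ and $Z_l=X_l$ for $l\ge1$. A prime denotes $d/dZ_0$ along the complexification of $\mathcal C$. On this curve,
$$\log X_i=\sum_{l<i}c_{il}Z_l+\log u_i,$$
where $u_i\in\cA_{n-1}$ is a unit. The last nonzero entry of $c_i-c_{i-1}$ is positive, where $c_0=0$. Let $k$ be the index of the last nonzero entry of $c_n$. Only $Z_0,\dots,Z_k$ occur in these sums.

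Fix a large $K$ such that $f$ is bounded on $\Omega_n(K)$, and put $H_i=X_i-KX_{i-1}$. Starting from the real point where $H_n=\varrho$ is large, we lift the arc $H_n=\varrho e^{i\vartheta}$, $|\vartheta|<\pi/2$, to the complex curve. Fix a small $\eta$. Continue as long as the lift stays in $\Omega_n(K)$, the function $Z_0$ has changed by less than $2$, and $\log Z_1,\dots,\log Z_k$ have changed by less than $\eta$. On this part of the lift we have the following estimates as $\varrho\to\infty$.

First, $(\log u_i)'\to0$. If $k=0$, all scales are free and $u_i=1$. Otherwise $X_1$ is large and nearly real, and $|X_s'|\le e^{C\re X_{s-1}}$ for $s>1$, so \eqref{dY} applies.

Next, the identity $Z_l'=Z_l\big(\sum_{l'}c_{ll'}Z_{l'}'+o(1)\big)$ shows inductively that $Z_0',\dots,Z_k'$ have arguments $O(\eta)$, and that
$$1=Z_0'\ll|Z_1'|\ll\dots\ll|Z_k'|.$$

Finally, if $l$ is the last index at which $c_i$ and $c_{i-1}$ differ, then $X_{i-1}/X_i$ and its derivative are $O(e^{-c\re Z_l}|Z_l'|)=o(1)$. Hence
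$$(\log H_i)'=\sum_lc_{il}Z_l'+o(1).$$

For $i<n$, both $(\log H_i)'$ and $(\log H_n)'-(\log H_i)'$ therefore have small arguments. It follows that $0<\re\,(d\log H_i/d\log H_n)<1$. So $|\arg H_i|\le|\vartheta|<\pi/2$ along the lift, and the lift cannot leave $\Omega_n(K)$. Moreover $d\log Z_l/d\log H_n\to0$ for $1\le l\le k$, and $Z_0$ changes by at most $\pi/2+o(1)$. Thus the whole arc lifts.

These lifts define a holomorphic inverse of $H_n$ on $\{\re H_n>0,\ |H_n|>\varrho_0\}$. There $f$ is bounded, and on the real axis it decays faster than every exponential. By the Phragm\'en-Lindel\"of principle, it vanishes.
\end{proof}

\begin{Lem}[Change of coordinate]\label{change}
Let $z$ be a small coordinate, and let $h=g(b)+\mathsf o\in\cA_n$ satisfy $g(0)=0$ and $\bd_zg(0)\ne0$. Replacing $z$ by $h$ gives a tower with the same germ of domain and the same algebra $\cA_n$, whose scales differ negligibly from the old ones. Moreover:

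\noindent(1) If $h\in\cA_l$, the change takes place in the tower formed by the first $l$ scales, and the higher scales remain the same functions.

\noindent(2) If $h-z=O(e^{-c\re X_l})$, or if $X_1,\dots,X_l$ do not depend on $z$, then the first $l$ scales are given by their old formulas in the new coordinates.
\end{Lem}

\begin{proof}
Write $h=g+r_1+\dots+r_n$. We change the coordinate to the partial sums in turn. The first step is the analytic inverse function theorem. Suppose that $g+r_1+\dots+r_{i-1}$ is already the coordinate $z$, and consider the map $z\mapsto z+r_i$ on the tower of height $i$.

This map moves points by $O(e^{-c\re X_i})$, which is much less than the radius in (T2). By Rouch\'e's theorem it is invertible as a germ, and it changes the scales negligibly. Taylor's formula on the polydiscs of (T2) shows that composition with it preserves $\cA_i$. The inverse is $z\mapsto z+s$, where $s=-r_i(z+s)$. Each iteration of this equation gains a factor $e^{-c\re X_i}$. So $s\in\cA_i$, and composition with the inverse also preserves $\cA_i$.

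We may therefore define the first $i$ scales by their old formulas in the new coordinate. We keep the higher scales as functions; the bound ones are still monomials times units. Properties (1) and (2) are clear from this construction.
\end{proof}

We also need three simpler operations. We may add a small coordinate. We may restrict to the zero set of a small coordinate that vanishes along the marked sequence. We may insert a new free scale whose marked values tend to infinity and are not comparable to those of any existing scale.

Suppose that $z/\m\to\gamma\ne0$ along the marked sequence, with $\gamma$ finite. To \textit{rescale} $z$, add the small coordinate $z'$ with marked values $z/\m-\gamma$, change $z$ to $z-\m(\gamma+z')$, and restrict to its zero set. This does not change the number of small coordinates. By Lemma \ref{change}(2),
\begin{equation}\label{promote}
\text{if $\m$ has level $l$, then $X_1,\dots,X_l$ do not depend on $z'$.}
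\end{equation}
The new real points form an open subset of the old ones, so nonzero functions remain nonzero by (T3). A small coordinate that cannot be rescaled is called \textit{exceptional}. Changes of coordinate and rescalings are called \textit{moves}. Under a move, $\m(g(b)+\mathsf o)$ becomes $\m'(g(\psi(b'))+\mathsf o)$, where $\psi$ is analytic and $\psi(0)=0$.

\begin{Pro}[Monomialization]\label{mono}
Finitely many of the above operations turn any $f\in\cA_n$ into zero or a monomial times a unit.
\end{Pro}

\begin{proof}
For the induction, we allow $f$ to depend on additional small parameters $p$, which enter neither the scales nor the moves. Call $f$ \textit{normal} if $f=0$, or if $f=\m(g(p,b)+\mathsf o)$ with $g(p,0)\not\equiv0$. Moves preserve normality.

\textit{Claim. After finitely many moves, either $f$ is normal or some small coordinate is exceptional.}

We use induction on the number $m$ of small coordinates. The case $m=0$ is Lemma \ref{QA}. In what follows, we stop as soon as an exceptional coordinate appears.

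\textit{Case 1: $b=(z,b')$ and no scale depends on $z$.} Apply the inductive hypothesis to the tower with small coordinates $b'$, treating $(p,z)$ as parameters. We may then assume that
$$g(p,z,0)=e(p)z^\mu+O(z^{\mu+1}),\qquad e\not\equiv0.$$
If $\mu=0$, then $f$ is normal. Otherwise we show how to lower $\mu$.

Choose a Taylor coefficient $\Theta=\bd_p^\beta|_{p=0}$ with $\Theta e\ne0$. Lemma \ref{change}, applied to $\m^{-1}\bd_z^{\mu-1}\Theta f$, shows that its zero set is a graph $z=h$, where $h$ belongs to the algebra and does not depend on $z$. Change $z$ to $z-h$. Taylor's formula in $z$ gives
$$f=\sum_{i<\mu}f_iz^i+z^\mu\m\big(\tilde g(p,z,b')+\mathsf o\big),\qquad\tilde g(p,0,0)=e(p),\qquad\Theta f_{\mu-1}=0.$$
The $f_i$ do not depend on $z$, so by induction we can make them all normal by moves that do not involve $z$.

Now rescale $z=\m_*(\gamma+z')$. At $b'=0$, the new leading coefficient of $f$ is a nonzero polynomial $\sum_{i\le\mu}e_i(p)(\gamma+z')^i$. Here $e_\mu$ is $e$ or $0$, and $\Theta e_{\mu-1}=0$. If this polynomial vanished to order $\mu$ at $z'=0$, it would equal $e(p)z'^\mu$. That would force $e_{\mu-1}=-\mu\gamma e$, which is impossible. So $\mu$ has decreased.

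\textit{Case 2: the general case.} Suppose that $X_1,\dots,X_l$ do not depend on some small coordinate. This holds for $l=0$, and $l=n$ is Case 1. For $l<n$ and $f\ne0$, taking leading coefficients gives
$$f=\m\big(f_*+O(e^{-c\re X_{l+1}})\big),\qquad0\ne f_*\in\cA_l.$$
Apply Case 1 to $f_*$ in the tower formed by the first $l$ scales. By Lemma \ref{change}(1), these moves extend to the full tower and preserve the displayed form. If $f_*$ becomes normal, so does $f$. Otherwise some coordinate is exceptional for the shorter tower. If it is not exceptional for the full tower, we rescale it by a monomial of level greater than $l$. By \eqref{promote}, we can then start again with $l+1$ in place of $l$. This proves the claim.

Finally, an exceptional coordinate $z$ can be removed. If it vanishes along the marked sequence, we restrict to $z=0$. Otherwise, subtract from $\log|z|$ multiples of the scales, for as long as the remainder is comparable to a scale. The final remainder $\pm Y$ is unbounded, because $z$ is exceptional. Insert $Y$ as a free scale. Then $z=\pm\m$ along the marked sequence for some monomial $\m$. Change $z$ to $z\mp\m$ and restrict to its zero set. In both cases $m$ decreases, so the process ends.
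\end{proof}

\subsection{The inequalities}
\begin{Thm}[\L ojasiewicz inequality for Dulac functions]\label{dulac}
Let $f$ be a scalar Dulac function of finitely many variables that vanishes at the corner, and let $x_j$ be real points tending to the corner. Then for some $k$, along a subsequence,
$$\Psi_k(|f(x_j)|)\le|\nabla f|(x_j).$$
\end{Thm}

\begin{proof}
We first build a tower whose marked sequence is $x_j$. Take the largest $L_i$ as a scale, subtract its limiting multiples from the others, and repeat. This is an affine change of the variables $L$ to scales of distinct orders and small coordinates.

For each of these scales $X$ in turn, subtract multiples of the current scales from $\log X$, until the remainder is either convergent, or unbounded and comparable to none of them. Use the remainder as a coordinate in place of $X$. In the first case it is a small coordinate, after we subtract its limit. In the second it is a new free scale, up to sign. Now $X$ is bound. Adding $a$ to the small coordinates, we obtain a tower in which each $L_i$ is an affine function of bound scales and small coordinates.

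If $X_q$ is the largest scale occurring in $L_i$, then $L_i\in\cA_{q-1}$ and $\re L_i\ge c\re X_q$. So $\Omega_n(K)$ maps into the domain of $f$ for large $K$. Expand $f$ by Lemma \ref{expand} in those $L_i$ that involve $X_n$. By induction on the height, the coefficients lie in $\cA_{n-1}$. Hence $f\in\cA_n$. The functions $y=(a,e^{-L_1/8},e^{-L_2/8},\dots)$ are bounded elements of $\cA_n$.

By Proposition \ref{mono}, we may assume that $f=\m u$ for a unit $u$, as there is nothing to prove if $f=0$. Let $i_1$ be the level of $\m$. If $X_{i_r}$ is bound, let $i_{r+1}$ be the level of its monomial. This chain ends at a free scale $Y=X_{i_k}$. Along the marked sequence, $\ell_r(|f|)\asymp X_{i_r}$.

Write $\bd=\bd/\bd Y$. We claim that along the marked sequence,
$$\bd X_{i_r}\asymp X_{i_r}\cdots X_{i_{k-1}},\qquad\bd X_i=o(\bd X_{i_r})\quad\text{for }i<i_r.$$
For $r=k$ this says that $\bd Y=1$, and the earlier scales do not depend on $Y$. Suppose it holds for $r+1$. The monomial of a bound $X_i$ with $i\le i_r$ has level at most $i_{r+1}$. Using \eqref{dY} for the unit, we get $\bd\log X_i=O(\bd X_{i_{r+1}})$, with comparability when $i=i_r$. Free scales have derivative $0$ or $1$. This proves the claim.

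It follows that $|\bd f|\asymp|f|\,\ell_1\cdots\ell_{k-1}$. On the other hand, the chain rule and \eqref{dY} give
$$|\bd f|\le C|\nabla f||\bd y|\le Ce^{-cY}|\nabla f|.$$
Since $Y\asymp\ell_k\to\infty$, the theorem follows.
\end{proof}

\begin{Thm}[\L ojasiewicz-Simon inequality for degenerating surfaces]\label{LS}
Let $(M_j,\e_j)$ be almost self-shrinking, with $F(M_j)\to F_\infty$. Then there is a $k$ such that, for all large $j$,
$$\Psi_k\big(|F(M_j)-F_\infty|\big)\le\e_j.$$
\end{Thm}

\begin{proof}
If not, a diagonal argument gives a subsequence along which the inequality eventually fails for every $k$. Apply Proposition \ref{reduce} to this subsequence, and Theorem \ref{dulac} to $f-F_\infty$. Since $\Psi_k(C\e_j^{4/3})\le\e_j$ for large $j$, we get $\Psi_k(|F(M_j)-F_\infty|)\le C\e_j$ along a further subsequence. Replacing $k$ by $k+1$ removes the constant, which is a contradiction.
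\end{proof}

\section{\bf Uniqueness for branched conical self-shrinkers}\label{sec:unique}

Passing to a double cover of the domain, we may assume that the surfaces are oriented whenever we apply Theorem \ref{LS}. Let $\widetilde M_\tau=e^{\tau/2}M_{-e^{-\tau}}$ be the rescaled flow, and let $\mu_\tau$ be its area measure weighted by $\rho$. By monotonicity, the area ratios are bounded, and $F(\widetilde M_\tau)$ decreases to a limit $F_\infty$ at the rate $\int|\varphi|^2\rho$. Put
$$\Delta(\tau)=F(\widetilde M_{\tau-1})-F(\widetilde M_\tau).$$
We have $\frac d{d\tau}\int\psi\,d\mu_\tau=\int(\langle D\psi,\varphi\rangle-\psi|\varphi|^2)\,d\mu_\tau$. So the bounded Lipschitz distance $\mathbf d$ satisfies
\begin{equation}\label{length}
\mathbf d(\mu_{\tau'},\mu_\tau)\le C\Delta(\tau)^{1/2}\quad\text{for }\tau'\in[\tau-1,\tau].
\end{equation}
The tangent flows correspond to the limit points of $\mu_\tau$.

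Given $C_*$, we say that the flow is \textit{conical up to radius $\rr$ at time $\tau$} if, in the original variables,
$$|A|\le C_*/|x|\quad\text{whenever}\quad t\le-e^{-\tau}\ \text{ and }\ C_*\sqrt{-t}\le|x|\le\rr e^{-\tau/2}.$$

\begin{Lem}\label{slice}
Suppose this holds with $\tau$ large and $\rr e^{-\tau/2}\le1$. Then for some $\tau'\in[\tau-\frac1{100},\tau]$, the surface $\widetilde M_{\tau'}$ satisfies conditions (1)--(3) of Definition \ref{almost}, with constants independent of $\tau$ and $\rr$, and with
$$\e=10\Delta(\tau)^{1/2}+e^{-\rr^2/8}.$$
\end{Lem}

\begin{proof}
Choose $\tau'$ by averaging so that (2) holds, and rescale so that it corresponds to $t=-1$. We have $7\log(1/\e)\le\frac78\rr^2$. So around each point $x$ of the region in (3), the curvature bound holds on a backward parabolic neighborhood of radius $c|x|$. The interior estimates \cite{EH,CY} give the bounds on $\nabla^kA$.

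The normal field $V=x^\perp-2t\mathbf H$ solves the linearized flow $(\bd_t^\perp-\Delta^\perp)V=\langle V,A_{ab}\rangle A_{ab}$, and equals $2\varphi$ at $t=-1$. Linear estimates on a backward parabolic neighborhood of radius one give $|\nabla^k\varphi|\le C_k\Delta(\tau)^{1/2}e^{(|x|+2)^2/8}$. This implies (3).
\end{proof}

The next extension result follows \cite{CS,LZ}. Let $\mu_\Sigma$ be the weighted area measure of $\Sigma$.

\begin{Pro}\label{extend}
In case (a) of Theorem \ref{main}, there are $\delta,R_1,C_*>0$ with the following property. If $\mathbf d(\mu_{\tau'},\mu_\Sigma)\le\delta$ for all $\tau'\in[\tau^-,\tau]$, then the flow is conical up to radius $R_1e^{(\tau-\tau^-)/2}$ at time $\tau$.
\end{Pro}

\begin{proof}
White's local regularity theorem \cite{W} provides $\eta>0$ such that a smooth flow whose Gaussian density ratios are below $1+\eta$ in a parabolic region has uniformly bounded curvature in any smaller region. Far from the origin, $\Sigma$ is locally empty or close to a multiplicity one plane. For large $R_1$ and small $\delta$, the area ratio bound therefore gives
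$$\frac1{4\pi s}\int_{\widetilde M_{\tau'}}e^{-|x-y|^2/(4s)}<1+\eta\quad\text{for }\big||y|-R_1\big|\le1,\ s\in[\tfrac12,1].$$
By monotonicity and White's theorem, the original flow satisfies $|A|\le Ce^{\tau'/2}$ when $|x|=R_1e^{-\tau'/2}$ and $-\frac14e^{-\tau'}\le t<0$. Letting $\tau'$ range over $[\tau^-,\tau]$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In case (b), let $\Sigma$ generate any tangent flow. Choose $\tau_j\to\infty$ with $\mu_{\tau_j}\to\mu_\Sigma$. By \eqref{length}, this convergence is uniform on $[\tau_j-s_j,\tau_j]$ for some $s_j\to\infty$ with $s_j\le\tau_j/2$. Suppose that $\mu_\tau$ does not converge. Then for some small $\delta>0$ there is a first time $\tau_j^+>\tau_j$ at which $\mathbf d(\mu_\tau,\mu_\Sigma)=\delta$.

Consider the integers $n\ge1$ with $\tau_j+n\le\tau_j^+$. At time $\tau_j+n$, the flow is conical up to radius
$$\rr_{j,n}=R_1e^{(n+s_j)/2}\ \text{ in case (a)},\qquad\rr_{j,n}=3\sqrt{\log(\tau_j+n)}\ \text{ in case (b)}.$$
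Put $e_{j,n}=e^{-\rr_{j,n}^2/8}$. In case (b), $e_{j,n}=(\tau_j+n)^{-9/8}$. In both cases $\sum_ne_{j,n}\to0$ as $j\to\infty$.

The slices given by Lemma \ref{slice}, for all pairs $(j,n)$, form one almost self-shrinking sequence. Write $g_n=F(\widetilde M_{\tau_j+n})-F_\infty$ and $\Delta_n=g_{n-1}-g_n$. By Theorem \ref{LS} and monotonicity, there is a $k$ such that, for all large $j$,
$$\Psi_k(g_n)\le10\Delta_n^{1/2}+e_{j,n}.$$
If $\Delta_n^{1/2}>e_{j,n}$ and $g_n>g_{n-1}/2$, this gives $\Delta_n^{1/2}\le11\Delta_n/\Psi_k(g_n)$. If $g_n\le g_{n-1}/2$, then $\Delta_n^{1/2}\le4(g_{n-1}^{1/2}-g_n^{1/2})$. So in every case,
$$\Delta_n^{1/2}\le e_{j,n}+4\big(g_{n-1}^{1/2}-g_n^{1/2}\big)+22\int_{g_n}^{g_{n-1}}\frac{ds}{\Psi_k(s)}.$$
Summing over $n$ and using \eqref{length}, we obtain
$$\mathbf d(\mu_{\tau_j},\mu_{\tau_j^+})\le C\Big(\sum_ne_{j,n}+g_0^{1/2}+\int_0^{g_0}\frac{ds}{\Psi_k(s)}+\Delta(\tau_j^+)^{1/2}\Big).$$
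The right side tends to zero as $j\to\infty$, while the left side tends to $\delta$. This contradiction shows that $\mu_\tau\to\mu_\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
The entropy of a self-shrinker is $F/4\pi$, and it bounds the area ratios. If there were infinitely many values, we could find such self-shrinkers $M_j$ with $F(M_j)\to F_\infty$ and $F(M_j)\ne F_\infty$. Interior estimates for the flows $\sqrt{-t}\,M_j$ bound the derivatives of $A$ on the ends. Since $\varphi=0$, the sequence is almost self-shrinking for any choice of $\e_j\to0$. The choice $\e_j=|F(M_j)-F_\infty|^2$ contradicts Theorem \ref{LS}.
\end{proof}

\end{document}
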